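\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{geometry}

\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\l{\lambda}
\def\f{\varphi}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\HH{\mathcal H}
\def\ee{\mathbf e}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Diff}{\operatorname{Diff}}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\title{Non-standard real-analytic realizations of all irrational rotations of the circle and of all odometers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every irrational rotation of the circle, Diophantine or not, and every odometer is metrically isomorphic to a uniquely ergodic, area preserving, real-analytic diffeomorphism of $\T^2$. More generally, every ergodic translation of an infinite compact metrizable abelian group of finite dimension $k$ has such a realization on $\T^{k+2}$, and on $\T^{k+1}$ if the group is connected. We also obtain $C^\infty$ realizations on manifolds with a torus action.
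\end{abstract}

\section{Introduction}

A \emph{smooth realization} of a measure preserving system is a diffeomorphism of a compact manifold which preserves a smooth positive measure and is metrically isomorphic to that system. If the system is a diffeomorphism to begin with, a realization that is not smoothly conjugate to it is called \emph{non-standard}. See \cite[section 7]{FK} for background. A recent preprint \cite{OA} gives a zero entropy system with no smooth realization. Here we consider the simplest ergodic systems, those with pure point spectrum.

Anosov and Katok \cite{AK} introduced the \emph{approximation by conjugation} method and found non-standard $C^\infty$ realizations of some Liouville rotations of the circle and of some translations of tori. Fayad, Saprykina and Windsor \cite{FSW} realized every Liouville rotation in the $C^\infty$ category, with unique ergodicity when the manifold is a torus. Benhenda \cite{Be1} realized some toral translations with one prescribed Liouville coordinate.

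In the real-analytic category, Banerjee \cite{Ba} constructed uniquely ergodic diffeomorphisms of $\T^2$ isomorphic to \emph{some} irrational rotations. Banerjee and Kunde \cite{BK} then realized on $\T^2$ the rotation by any irrational $\a$ such that, for every $k$, the inequality $|\a-p/q|<\exp(-\exp(k^q))$ has a solution. They also realized some translations of $\T^h$, for each $h$.

Two basic cases were left open by these works, even in the $C^\infty$ category and with a free choice of manifold. The first is whether a Diophantine rotation can be realized on a manifold other than the circle; see \cite{FK}, \cite{FSW} and \cite{Be2}. The second is whether an odometer, or any ergodic system with an odometer factor, can be realized at all; see \cite{FW} and \cite[section 5.1]{Bu}. (Odometers are always infinite in this paper.) We answer both questions positively, by real-analytic diffeomorphisms of $\T^2$.

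We write eigenvalues additively, as elements of $\T:=\R/\Z$. An abelian group has \emph{Pr\"ufer rank at most $m$} if each of its finitely generated subgroups can be generated by $m$ elements.

\begin{theorem}\label{main}
Let $d\geq2$ and let $\Gamma\subset\T$ be a countably infinite subgroup of Pr\"ufer rank at most $d-1$. Then there is a minimal, uniquely ergodic, real-analytic diffeomorphism $T$ of $\T^d$ which preserves the Lebesgue measure and has pure point spectrum with group of eigenvalues $\Gamma$.

The lifts of $T$ and $T^{-1}$ extend to entire maps, and $T$ can be chosen arbitrarily close to any given translation on any given complex strip.
\end{theorem}

By the theorem of Halmos and von Neumann \cite{HN}, ergodic systems with pure point spectrum and the same eigenvalues are metrically isomorphic. For an ergodic translation of a compact metrizable abelian group $G$, the group of eigenvalues is isomorphic to the dual of $G$. Its torsion-free rank is $\dim G$, and it has no torsion when $G$ is connected. Finite subgroups of $\T$ are cyclic, so its Pr\"ufer rank is at most $\dim G+1$, and at most $\dim G$ in the connected case. This gives:

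\begin{corollary}\label{cor}
Each of the following is metrically isomorphic to a minimal, uniquely ergodic, Lebesgue measure preserving, real-analytic diffeomorphism of $\T^d$:
\begin{enumerate}
\item every irrational rotation of the circle and every odometer, for all $d\geq2$;
\item every ergodic translation of a connected compact metrizable abelian group of dimension $k\geq 1$, such as a torus or a solenoid, for all $d\geq k+1$;
\item every ergodic translation of an infinite compact metrizable abelian group of dimension $k$, for all $d\geq k+2$.
\end{enumerate}
\end{corollary}

We prove two complements. The first says that for rotations our examples can be made isomorphic extensions in the sense of Downarowicz and Glasner \cite{DG}. Haupt and J\"ager \cite{HJ} obtained smooth extensions of this kind on $\T^2$ for certain irrational rotations.

\begin{theorem}\label{continuous}
For an ergodic translation of $\T^k$ and $d\geq k+1$, the isomorphism in Corollary \ref{cor} can be chosen to be a continuous semiconjugacy $\T^d\to\T^k$.
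\end{theorem}

\begin{theorem}\label{smooth}
Let $d$ and $\Gamma$ be as in Theorem \ref{main}. Let $M$ be a compact connected manifold with an effective smooth action of $\T^d$ preserving a smooth positive probability measure. Then $M$ has an ergodic $C^\infty$ diffeomorphism preserving this measure, with pure point spectrum and group of eigenvalues $\Gamma$. In particular, every irrational rotation and every odometer has a smooth realization on every sphere of dimension at least three.
\end{theorem}

We do not treat groups of infinite rank, and we do not claim that the bounds on $d$ are optimal. For special translations they are not, by \cite{AK} and \cite{BK}.

In the classical scheme one perturbs a rotation number inside a fixed circle action. The eigenvalues then move at every step, and convergence forces their limit to be Liouville. We instead perturb a translation of $\T^d$ \emph{transversally} to its orbit closures, by a small vector with coordinates in $\Gamma$. All the eigenvalues obtained so far are kept exactly. Since $\Gamma$ is dense in $\T$, the perturbation can be as small as convergence requires.

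The simplest instance is to replace the translation by $(\a,0)$ with the translation by $(\a,b\a)$, where $b$ is a large integer and $b\a$ is close to $0$ in $\T$. The function
\[
\xi(x,y)=x+\frac{\{y-bx\}}{b}\in\T
\]
increases by $\a$ under the new translation. It is within $1/b$ of $x$ and satisfies $b\xi=y$. So one eigenfunction is close to the old eigenfunction and at the same time almost separates points. There is no conflict with KAM theory, whose hypotheses concern the rotation vector of $T$. Our rotation vectors are rapid limits of resonant ones.

Several ingredients come from earlier work. The scheme of successive conjugations is that of \cite{AK}. Explicitly invertible analytic conjugacies on the torus were used in \cite{S}, and the device of first building a discontinuous conjugacy from shears and then approximating each shear by an entire one is taken from \cite{Ba} and \cite{BK}. Related constructions on $\T^2$, with a continuous circle factor whose fibres are wild, appear in \cite{BCJ} and \cite{HJ}.


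\section{Preliminaries}\label{prelim}

We write $\mu$ for the Lebesgue measure on $\T^d$, $\l_K$ for the Haar probability measure of a closed subgroup $K$, and $|z|$ for the distance from $z$ to $0$ in the maximum norm. The standard basis vectors are $\ee_1,\dots,\ee_d$, the fractional part of $t$ is $\{t\}$, and $e(t):=\exp(2\pi it)$. A nonzero function $f$ is an eigenfunction of $T$ with eigenvalue $\g\in\T$ if $f\circ T=e(\g)f$. From now on $d$ and $\Gamma$ are as in Theorem \ref{main}.

\subsubsection*{The topology of real-analytic diffeomorphisms}

As in \cite{BK}, let $\Diff^\omega_\infty(\T^d,\mu)$ be the group of $\mu$-preserving diffeomorphisms $T$, homotopic to the identity, such that a lift $\hat T$ and its inverse extend to entire maps of $\C^d$. For $\rho\geq0$ put
\[
d_\rho(S,T):=\max_{\pm}\ \inf_{k\in\Z^d}\ \sup_{|\operatorname{Im}z|\leq\rho}|\hat S^{\pm1}(z)-\hat T^{\pm1}(z)-k|.
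\]
A sequence which is Cauchy for every $d_\rho$ converges in this group. Indeed, suitable lifts and their inverses converge locally uniformly, the limits are entire and inverse to each other, and invariance of $\mu$ passes to uniform limits.

A \emph{shear} is a map $z\mapsto z+\psi(z)\ee_i$ of $\T^d$, where $\psi$ is a real trigonometric polynomial not depending on $z_i$. Let $\HH$ be the group generated by the shears and $GL_d(\Z)$. Every $H\in\HH$ preserves $\mu$ and lifts to a holomorphic automorphism $\hat H$ of $\C^d$. Write $R_v(z):=z+v$. The map $\hat H(\hat H^{-1}(z)+v)-z$ is continuous in $(z,v)\in\C^d\times\R^d$ and $\Z^d$-periodic in $z$. Hence, for fixed $H\in\HH$,
\begin{equation}\label{cont}
v\mapsto H\circ R_v\circ H^{-1}\in\Diff^\omega_\infty(\T^d,\mu)\quad\text{is continuous for every }d_\rho .
\end{equation}

\subsubsection*{Translations of the torus}

For $v\in\T^d$ let $\gen v:=\{l\cdot v:l\in\Z^d\}\subset\T$, and let $K_v$ be the closure of $\Z v$ in $\T^d$. A vector $l\in\Z^d$ annihilates $K_v$ exactly when $l\cdot v=0$. Put $C_q:=\frac1q\Z/\Z$. The next lemma is the only place where the bound on the rank of $\Gamma$ is used.

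\begin{lemma}\label{normal}
Let $v\in\Gamma^d$, $v\neq0$. There are $A\in GL_d(\Z)$ and $1\leq m\leq d-1$ such that $K_{Av}=K\times\{0\}\subset\T^m\times\T^{d-m}$, where either $K=\T^m$, or $K=\T^{m-1}\times C_q$ with $q\geq2$.
\end{lemma}

\begin{proof}
Let $m\leq d-1$ be the least number of generators of $\gen v$. The torsion subgroup of $\gen v$ is cyclic, so $\gen v\cong\Z^{m-1}\times\Z/q\Z$ with $q=0$ or $q\geq2$. This group is the quotient of $\Z^d$ by $\{l:l\cdot v=0\}$. By the Smith normal form, $\Z^d$ has a basis $b_1,\dots,b_d$ such that this kernel is generated by $qb_m,b_{m+1},\dots,b_d$. Let $A$ have rows $b_1,\dots,b_d$. The annihilator of $K_{Av}$ is then generated by $q\ee_m,\ee_{m+1},\dots,\ee_d$, which gives the claim.
\end{proof}

We will also use the following remark. If probability measures $\nu_j$ on $\T^d$ converge weakly to $\nu$ and $\f\in C(\T^d)$, then
\begin{equation}\label{unif}
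\int\f(z+k)\,d\nu_j(k)\longrightarrow\int\f(z+k)\,d\nu(k)\quad\text{uniformly in }z,
\end{equation}
because the translates of $\f$ form a compact subset of $C(\T^d)$.

\subsubsection*{The approximation by conjugation scheme}

A map $\xi$ with values in a closed subgroup $K$ is \emph{$K$-equivariant} if $\xi(z+k)=\xi(z)+k$ for all $z$ and all $k\in K$. A \emph{stage} is a triple $(H,v,\xi)$ in which
\begin{itemize}
\item $H\in\HH$;
\item $v\in\Gamma^d$ is nonzero, and $\gen v$ is infinite unless $\Gamma$ is a torsion group;
\item $\xi:\T^d\to K_v$ is a $K_v$-equivariant Borel map.
\end{itemize}
A stage determines a diffeomorphism and, for each $\g\in\gen v$, a function:
\begin{equation}\label{stage}
T:=H\circ R_v\circ H^{-1},\qquad f_\g:=e\big(l\cdot(\xi\circ H^{-1})\big)\quad\text{where }l\in\Z^d,\ l\cdot v=\g.
\end{equation}
The choice of $l$ does not matter, since $\xi$ takes values in $K_v$. Equivariance gives $f_\g\circ T=e(\g)f_\g$. For $A\in GL_d(\Z)$, the stage
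\begin{equation}\label{change}
(H\circ A^{-1},\ Av,\ A\circ\xi\circ A^{-1})
\end{equation}
determines the same $T$, the same group $\gen v$ and the same functions $f_\g$.

We will construct stages $(H_n,v_n,\xi_n)$ inductively. After a change \eqref{change} we have $v_n=(w,0)$ as in Lemma \ref{normal}. We then choose $h_{n+1}\in\HH$ commuting with $R_{v_n}$ and set $H_{n+1}=H_n\circ h_{n+1}$. Only afterwards do we choose $v_{n+1}=(w,\b)$, with $\b$ very small.


\section{Three measure theoretic lemmas}\label{mt}

The first lemma identifies the limit. It replaces the lemmas on sequences of partitions used in \cite{AK} and \cite{Ba}.

\begin{lemma}\label{criterion}
Let $\nu$ be a Borel probability measure on a compact metric space $X$, and let $T_n,T$ be $\nu$-preserving homeomorphisms with $T_n\to T$ uniformly. Let $\Lambda_1\subset\Lambda_2\subset\cdots$ be nonempty finite sets with union $\Gamma$. For $\g\in\Lambda_n$ let $f_{n,\g}$ be an eigenfunction of $T_n$ of modulus one with eigenvalue $\g$. Assume that
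\begin{enumerate}
\item[(i)] $\|f_{n+1,\g}-f_{n,\g}\|_2\leq2^{-n}/\#\Lambda_n$ for $\g\in\Lambda_n$;
\item[(ii)] for every $\f$ in a dense subset of $L^2(\nu)$, the distance from $\f$ to $V_n:=\operatorname{span}\{f_{n,\g}:\g\in\Lambda_n\}$ tends to $0$.
\end{enumerate}
Then the limits $f_\g:=\lim_nf_{n,\g}$, $\g\in\Gamma$, form an orthonormal basis of $L^2(\nu)$ and satisfy $f_\g\circ T=e(\g)f_\g$. In particular $T$ is ergodic and has pure point spectrum with group of eigenvalues $\Gamma$.
\end{lemma}

\begin{proof}
By (i) the limits exist, and $\|f_\g-f_{n,\g}\|_2\leq2^{1-n}/\#\Lambda_n$ for $\g\in\Lambda_n$. We have $f\circ T_n\to f\circ T$ in $L^2$ for continuous $f$, hence for all $f\in L^2$. So the eigenvalue equation passes to the limit. Unit eigenfunctions with distinct eigenvalues are orthonormal.

The orthogonal projection of $\f$ to $V_n$ is $\sum_{\g\in\Lambda_n}c_\g f_{n,\g}$ with $|c_\g|\leq\|\f\|_2$. Therefore
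\[
\Big\|\f-\sum_{\g\in\Lambda_n}c_\g f_\g\Big\|_2\leq\operatorname{dist}(\f,V_n)+2^{1-n}\|\f\|_2 .
\]
By (ii) the $f_\g$ form a basis. It follows that $T$ has no other eigenvalues and that the eigenvalue $0$ is simple.
\end{proof}

The second lemma produces the equivariant maps.

\begin{lemma}\label{retract}
Let $K'\subset L$ be closed subgroups of $\T^d$, and suppose that every point of $L$ is at distance less than $\d$ from $K'$. Then there is a $K'$-equivariant Borel map $P:L\to K'$ with $|P(z)-z|<\d$ for all $z\in L$.
\end{lemma}

\begin{proof}
The quotient map $L\to L/K'$ is a submersion of compact Lie groups, and each of its fibres meets the open ball of radius $\d$ about $0$. So near every point of $L/K'$ it has a continuous section with values in that ball. Patch finitely many of these into a Borel section $\sigma$, and put $P(z):=z-\sigma(z+K')$.
\end{proof}

The third lemma is a form of Lusin's theorem.

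\begin{lemma}\label{lusin}
Let $F:X\to Y$ be a Borel map between compact metric spaces, $\nu$ a Borel probability measure on $X$, and $\e>0$. There is $\d>0$ with the following property. If $U,V$ are measurable maps from a probability space to $X$, both with distribution $\nu$, and $\int\operatorname{dist}(U,V)<\d$, then $\int\operatorname{dist}(F\circ U,F\circ V)<\e$.
\end{lemma}

\begin{proof}
Given $\eta>0$, take a compact set $E$ with $\nu(E)>1-\eta$ on which $F$ is continuous. Take $\tau>0$ such that $\tau$-close points of $E$ have $\eta$-close images. The last integral is at most $\eta+(2\eta+\d/\tau)\operatorname{diam}Y$. Choose first $\eta$ and then $\d$ small.
\end{proof}

In particular, if $\nu$-preserving maps $S_j$ converge in measure to a $\nu$-preserving map $S$, then $F\circ S_j\to F\circ S$ in measure. Composition of $\nu$-preserving maps is also continuous for convergence in measure. Indeed, if $S'_j\to S'$ as well, then $S\circ S_j'\to S\circ S'$, while $\operatorname{dist}(S_j\circ S'_j,S\circ S'_j)$ has the same distribution as $\operatorname{dist}(S_j,S)$.


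\section{Construction of the conjugating diffeomorphism and of the next translation}\label{hn}

In this section $K\subset\T^m$ is one of the groups in Lemma \ref{normal}, and $r:=d-m\geq1$. We write $z=(x,y)\in\T^m\times\T^r$, identify $K$ with $K\times\{0\}$, and put
\[
L:=K\times\T^r .
\]
Define $\kappa:\T^m\to K$ to be the identity if $K=\T^m$, and
\[
\kappa(x):=\big(x_1,\dots,x_{m-1},\lfloor qx_m\rfloor/q\big)\qquad\text{if }K=\T^{m-1}\times C_q .
\]
The map $\Theta(x,y):=(\kappa(x),y)$ from $\T^d$ to $L$ is $L$-equivariant, so it sends $\mu$ to $\l_L$. The conjugacy $h_{n+1}$ will be supplied by the following proposition.

\begin{proposition}\label{key}
Let $\xi:\T^d\to K$ be a $K$-equivariant Borel map, $\Phi\subset C(\T^d)$ a finite set, and $\e>0$. There are $h\in\HH$, commuting with $R_k$ for all $k\in K$, and trigonometric polynomials $u_\f$, $\f\in\Phi$, such that
\begin{enumerate}
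\item[(a)] $\int|\xi(h(x,y))-\kappa(x)|\,d\mu<\e$;
\item[(b)] $\|\f\circ h-u_\f\circ\Theta\|_2<\e$ for $\f\in\Phi$;
\item[(c)] $\sup_z\big|\int\f(h(z+k))\,d\l_L(k)-\int\f\,d\mu\big|<\e$ for $\f\in\Phi$.
\end{enumerate}
\end{proposition}

Property (a) will keep the old eigenfunctions almost unchanged, (b) will make the new ones almost span, and (c) will give unique ergodicity.

\begin{proof}[Proof when $K=\T^m$]
Here $\xi(x,y)=x+c(y)$ for a bounded Borel map $c:\T^r\to\R^m$. Let $a$ be a Fej\'er mean of $-c$ with $\int|a+c|\,dy<\e$, and put $h(x,y):=(x+a(y),y)$. This gives (a). Since $L=\T^d$ and $\Theta$ is the identity, (b) follows from the density of trigonometric polynomials and (c) from the invariance of $\mu$.
\end{proof}

In the next two subsections $K=\T^{m-1}\times C_q$, and we abbreviate $t:=x_m$. Thus $\ee_m$ is the direction of $t$ and $\ee_{m+1}$ is the direction of $y_1$.

\subsubsection*{A discontinuous version of the conjugating diffeomorphism}

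For a positive integer $N$ and a Borel map $\tilde a:\T^r\to K$ define
\begin{align*}
\tilde h_1(x,y)&:=(x+\tilde a(y),y),\\
\tilde h_2(z)&:=z+\frac{\{qt\}}{qN}\,\ee_{m+1},\\
h_3(z)&:=z-Ny_1\,\ee_m .
\end{align*}
These are $\mu$-preserving bijections commuting with the translations by $K$, and $h_3\in GL_d(\Z)$. Put $g:=h_3\circ\tilde h_2$ and $\tilde h:=g\circ\tilde h_1$. Since $\Theta(z)=z-\frac{\{qt\}}q\ee_m$, we have the identity
\begin{equation}\label{turn}
g(z)=h_3(\Theta(z))+\frac{\{qt\}}{qN}\,\ee_{m+1}.
\end{equation}
So $g$ maps each fibre of $\Theta$, which is a segment of length $1/q$, to a segment of length $1/(qN)$.

\begin{lemma}\label{disc}
For all large $N$ one can choose $\tilde a$ and the polynomials $u_\f$ so that $\tilde h$ satisfies (a) and (b), and $h_3$ satisfies (c).
\end{lemma}

\begin{proof}
(a) For $s\in[0,1)$ let $J_s(z):=\Theta(z)+\frac sq\ee_m$. On $[0,1)\times\T^d$, both $(s,z)\mapsto g(z)$ and $(s,z)\mapsto g(J_sz)$ have distribution $\mu$. As $\Theta\circ J_s=\Theta$, identity \eqref{turn} shows that they are $1/N$-close. By Lemma \ref{lusin} and Fubini's theorem, for each large $N$ there is $s$ with
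\[
\int|\xi(g(z))-\xi(g(J_sz))|\,d\mu(z)<\e .
\]
Put $\tilde a(y):=-\xi(g(J_s(0,y)))\in K$. The map $\xi\circ g$ is $K$-equivariant and $J_s(x,y)=J_s(0,y)+\kappa(x)$. Hence
\[
\xi(g(J_s(x,y)))=\kappa(x)-\tilde a(y),\qquad \xi(\tilde h(x,y))=\xi(g(x,y))+\tilde a(y).
\]
The inequality above is therefore (a) for $\tilde h$.

(b) Since $\tilde a$ takes values in $K$, we have $\Theta\circ\tilde h_1=\tilde h_1\circ\Theta$. By \eqref{turn}, $\tilde h$ is uniformly $1/N$-close to $h_3\circ\tilde h_1\circ\Theta$. So for large $N$, whatever $\tilde a$ is,
\[
\sup|\f\circ\tilde h-(\f\circ h_3\circ\tilde h_1)\circ\Theta|<\e/2 .
\]
Choose a trigonometric polynomial $u_\f$ within $\e/2$ of $\f\circ h_3\circ\tilde h_1$ in $L^2(\l_L)$. As $\Theta$ sends $\mu$ to $\l_L$, (b) follows.

(c) We have $l\cdot h_3(k)=(l-Nl_m\ee_{m+1})\cdot k$. So the Fourier coefficient of $(h_3)_*\l_L$ at $l\in\Z^d$ vanishes unless $l_{m+1}=Nl_m$ and $l_i=0$ for all $i\neq m,m+1$. For fixed $l\neq0$ this condition fails when $N$ is large. Thus $(h_3)_*\l_L\to\mu$ weakly as $N\to\infty$. Now use $h_3(z+k)=h_3(z)+h_3(k)$ and \eqref{unif}.
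\end{proof}

\subsubsection*{The real-analytic conjugating diffeomorphism}

\begin{proof}[Proof of Proposition \ref{key} when $K=\T^{m-1}\times C_q$]
Fix $N$, $\tilde a$ and $u_\f$ as in Lemma \ref{disc}. For trigonometric polynomials $a:\T^r\to\R^m$ and $\psi:\T\to\R$ put
\[
h_1(x,y):=(x+a(y),y),\qquad h_2(z):=z+\psi(qt)\,\ee_{m+1},\qquad h:=h_3\circ h_2\circ h_1 .
\]
Then $h\in\HH$ commutes with the translations by $K$. The inequalities (a) and (b) for $\tilde h$ are strict. By the remarks after Lemma \ref{lusin}, there is $\d>0$ such that $h$ also satisfies them whenever
\[
\int_0^1\Big|\psi(s)-\frac{s}{qN}\Big|\,ds<\d\qquad\text{and}\qquad\int_{\T^r}|a(y)-\tilde a(y)|\,dy<\d ,
\]
the second distance being measured in $\T^m$. Both integrals can be made arbitrarily small, because trigonometric polynomials are dense in $L^1$. Fix such a $\psi$.

To obtain (c), consider any coset $z+L$ with the translate of $\l_L$. The map $\tilde h_1$ preserves this coset and its measure, since $\tilde a(y)\in K$. So does $h_2$: the function $qt\in\T$ is constant on the coset, so $h_2$ acts there as a translation by an element of $L$. Hence, for every $z$,
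\begin{equation}\label{coset}
\int\f\circ h_3\circ h_2\circ\tilde h_1(z+k)\,d\l_L(k)=\int\f\circ h_3(z+k)\,d\l_L(k).
\end{equation}
Let $\omega$ be a bounded common modulus of continuity of the functions $\f\circ h_3\circ h_2$, $\f\in\Phi$. On every coset the coordinate $y$ is uniformly distributed in $\T^r$. So replacing $\tilde h_1$ by $h_1$ changes the left side of \eqref{coset} by at most
\[
\int_{\T^r}\omega\big(|a(y)-\tilde a(y)|\big)\,dy .
\]
This bound does not depend on $z$, and it tends to $0$ as $a\to\tilde a$ in $L^1$. Since $h_3$ satisfies (c), so does $h$ when $a$ is close enough to $\tilde a$.
\end{proof}

\subsubsection*{The next translation}

We return to a general $K$.

\begin{lemma}\label{beta}
Let $w\in\Gamma^m$ with $K_w=K$, and assume that $\gen w$ is infinite or that $\Gamma$ is a torsion group. Let $\g^*\in\Gamma$. There are $\b_j\in\Gamma^r$ with $\b_j\to0$ such that $\g^*\in\gen{(w,\b_j)}$ for all $j$, and the Haar measures of the groups $K_{(w,\b_j)}\subset L$ converge weakly to $\l_L$.
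\end{lemma}

\begin{proof}
Let $B:=\{b\in\Gamma:\g^*\in\gen w+\Z b\}$. Every neighbourhood of $0$ contains infinitely many elements of $B$. Indeed, if $\gen w$ is infinite, then $B$ contains the dense set $\g^*+\gen w$. If $\Gamma$ is a torsion group, then, being infinite, it has arbitrarily large finite subgroups containing $\g^*$. Each of them is some $C_Q$, and then $1/Q\in B$.

Choose the coordinates of $\b_j$ one after another in $B$, within $1/j$ of $0$, so that
\[
l\cdot w+l'\cdot\b_j\neq0\qquad\text{for all }(l,l')\in\Z^m\times\Z^r\text{ with }|l|,|l'|\leq j,\ l'\neq0 .
\]
This is possible because the conditions in which the last nonzero entry of $l'$ is the $i$th exclude only finitely many values of the $i$th coordinate.

The Fourier coefficient of the Haar measure of $K_{(w,\b_j)}$ at $(l,l')$ is $1$ if $l\cdot w+l'\cdot\b_j=0$, and is $0$ otherwise. For fixed $(l,l')$ and large $j$, it is thus $1$ exactly when $l'=0$ and $l\cdot w=0$. These are the Fourier coefficients of $\l_L$.
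\end{proof}


\section{Existence of a limiting diffeomorphism with the prescribed spectrum}\label{limit}

We first assemble the inductive step.

\begin{proposition}\label{step}
Let $(H,v,\xi)$ be a stage, with $T$ and $f_\g$ as in \eqref{stage}. Let $\Lambda\subset\gen v$ and $\Phi\subset C(\T^d)$ be finite, and let $\g^*\in\Gamma$ and $\e,\rho>0$. There is a stage $(H',v',\xi')$ with $\gen{v'}\supset\gen v\cup\{\g^*\}$ whose diffeomorphism $T'$ and eigenfunctions $f'_\g$ satisfy:
\begin{enumerate}
\item[(1)] $d_\rho(T',T)<\e$;
\item[(2)] $\|f'_\g-f_\g\|_2<\e$ for $\g\in\Lambda$;
\item[(3)] each $\f\in\Phi$ is within $\e$ in $L^2$ of a finite linear combination of the $f'_\g$;
\item[(4)] $\sup_z\big|\int\f(H'(z+k))\,d\l_{K_{v'}}(k)-\int\f\,d\mu\big|<\e$ for $\f\in\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{normal} and \eqref{change} we may assume that $v=(w,0)$, with $K_v=K$ as in section \ref{hn}. For $\g\in\Lambda$ choose $l_\g\in\Z^m$ with $l_\g\cdot w=\g$. Take $0<\eta<\e$ with $4\pi\|l_\g\|_1\eta<\e^2$ for all $\g\in\Lambda$. Apply Proposition \ref{key} to $\xi$, the functions $\f\circ H$ with $\f\in\Phi$, and $\eta$. Call the resulting conjugacy $h$ and the polynomials $u_\f$, and set $H':=H\circ h$.

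Let $\b_j$ be given by Lemma \ref{beta} and put $K_j:=K_{(w,\b_j)}$. Since $\l_{K_j}\to\l_L$ and $\l_L$ has support $L$, we have $\max_{z\in L}\operatorname{dist}(z,K_j)\to0$. Lemma \ref{retract} gives $K_j$-equivariant Borel maps $P_j:L\to K_j$ converging uniformly to the identity of $L$. Put
\[
v':=(w,\b_j),\qquad\xi':=P_j\circ\Theta .
\]
As $\Theta$ is $L$-equivariant, $(H',v',\xi')$ is a stage, and $\gen{v'}\supset\gen v\cup\{\g^*\}$. We check that (1)--(4) hold for all large $j$. Note that $H'$ does not depend on $j$.

(1) Since $h$ commutes with $R_v$, we have $T=H'\circ R_v\circ H'^{-1}$. Now use $v'\to v$ and \eqref{cont}.

(2) We have $(l_\g,0)\cdot v'=\g$. So $f'_\g\circ H'=e((l_\g,0)\cdot(P_j\circ\Theta))$, which converges uniformly to $e(l_\g\cdot\kappa(x))$. On the other hand $f_\g\circ H'=e(l_\g\cdot(\xi\circ h))$. From $|e(s)-e(s')|^2\leq4\pi|s-s'|$ and (a) we get
\[
\lim_{j\to\infty}\|f'_\g-f_\g\|_2^2\leq4\pi\|l_\g\|_1\eta<\e^2 .
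\]

(3) The function $u_\f\circ\xi'\circ H'^{-1}$ is a finite linear combination of the $f'_\g$. Its distance from $\f$ is $\|u_\f\circ P_j\circ\Theta-\f\circ H\circ h\|_2$. By (b), the limit of this distance is less than $\eta$.

(4) This follows from (c) and \eqref{unif}, applied to $\f\circ H'$ and $\l_{K_j}\to\l_L$.
\end{proof}

\subsubsection*{The limiting diffeomorphism}

Enumerate $\Gamma=\{\g_1,\g_2,\dots\}$, fix a dense sequence $\f_1,\f_2,\dots$ in $C(\T^d)$, and fix $\rho>0$. Let $H_1$ be the identity and let $v_1$ be any vector allowed in a stage. Such vectors are dense in $\T^d$, because $\Gamma$ is dense in $\T$, and so are the nonzero multiples of any element of infinite order. Take $\xi_1$ from Lemma \ref{retract} with $L=\T^d$ and $\d=1$, and put $\Lambda_1:=\{0\}$.

Suppose that we have the stage $(H_n,v_n,\xi_n)$, with diffeomorphism $T_n$ and eigenfunctions $f_{n,\g}$, and a finite set $\Lambda_n\subset\gen{v_n}$. Choose a number $\tau_n>0$. It is arbitrary for now; section \ref{ue} will impose an upper bound depending only on what has been constructed up to this point. Put
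\[
\e_n:=2^{-n}\min\{1/\#\Lambda_n,\ \tau_1,\dots,\tau_n\}.
\]
Apply Proposition \ref{step} with $\Lambda_n$, $\{\f_1,\dots,\f_n\}$, $\g_n$, $\e_n$ and $\rho+n$ to obtain the next stage. Let $\Lambda_{n+1}\subset\gen{v_{n+1}}$ be a finite set containing $\Lambda_n$, $\g_n$ and all the eigenvalues used in (3).

\begin{proposition}\label{conv}
The sequence $T_n$ converges to some $T\in\Diff^\omega_\infty(\T^d,\mu)$, and $d_\rho(T,T_n)\leq\tau_n$ for all $n$. The diffeomorphism $T$ is ergodic and has pure point spectrum with group of eigenvalues $\Gamma$.
\end{proposition}

\begin{proof}
By (1), $d_{\rho+n}(T_{n+1},T_n)<\e_n\leq2^{-n}$. So the sequence is Cauchy on every strip, and $d_\rho(T,T_n)\leq\sum_{i\geq n}2^{-i}\tau_n\leq\tau_n$. Properties (2) and (3) give hypotheses (i) and (ii) of Lemma \ref{criterion}.
\end{proof}

Since $T_1=R_{v_1}$, the choice of $v_1$ and $\tau_1$ puts $T$ as close as we wish to any given translation in the metric $d_\rho$.

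\subsubsection*{Continuity of the isomorphism for toral translations}

\begin{proposition}\label{semiconj}
Let $\Gamma=\gen\a$, where $\a\in\T^k$ defines an ergodic translation and $k\leq d-1$. The construction can be carried out so that there is a continuous map $F:\T^d\to\T^k$ which satisfies $F\circ T=F+\a$ and is a metric isomorphism.
\end{proposition}

\begin{proof}
We keep every stage in the form
\[
v_n=(\a,0),\qquad\xi_n(x,y)=x+c_n(y),\qquad c_n:\T^{d-k}\to\R^k,\quad\sup|c_n|\leq2^{-n},
\]
starting with $c_1=0$. Here $K=\T^k$, so the conjugacy is $h(x,y)=(x+a(y),y)$ with $a$ a Fej\'er mean of $-c_n$. In particular $\sup|a|\leq2^{-n}$. In the proof of Proposition \ref{step}, take $j$ so large that also $\sup_z|P_j(z)-z|\leq2^{-n-1}$. We have $\b_j=D\a$ for an integer matrix $D$. Apply \eqref{change} to the new stage with $A(x,y):=(x,y-Dx)$. The result is
\[
H_{n+1}=H_n\circ h\circ A^{-1},\qquad v_{n+1}=(\a,0),\qquad\xi_{n+1}=A\circ P_j\circ A^{-1}.
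\]
Since $A$ does not change $x$, this stage again has the required form.

Let $F_n$ be the $x$-component of $H_n^{-1}$. Then $F_n\circ T_n=F_n+\a$ and $\sup|F_{n+1}-F_n|\leq2^{-n}$. So $F_n$ converges uniformly to a continuous map $F$ with $F\circ T=F+\a$. The maps $\xi_n\circ H_n^{-1}$ converge to $F$ too. By Lemma \ref{criterion}, the functions $e(l\cdot F)$, $l\in\Z^k$, form an orthonormal basis of $L^2(\mu)$. Hence $F$ sends $\mu$ to the Lebesgue measure of $\T^k$, and composition with $F$ maps $L^2(\T^k)$ onto $L^2(\mu)$. Thus $F$ is a metric isomorphism.
\end{proof}


\section{Proof of unique ergodicity}\label{ue}

\begin{proposition}
If $\tau_2,\tau_3,\dots$ are successively chosen small enough, then $T$ is uniquely ergodic and minimal.
\end{proposition}

\begin{proof}
For any $v$ and any continuous $\f$, the Birkhoff averages of $\f$ under $R_v$ converge uniformly to $z\mapsto\int\f(z+k)\,d\l_{K_v}(k)$, as one checks on characters. Apply this to $v_{n+1}$ and $\f_j\circ H_{n+1}$. By property (4) in Proposition \ref{step}, there is $N_n$ such that $S=T_{n+1}$ satisfies
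\begin{equation}\label{birkhoff}
\sup_z\Big|\frac1{N_n}\sum_{i=0}^{N_n-1}\f_j(S^iz)-\int\f_j\,d\mu\Big|<\e_n\qquad\text{for }1\leq j\leq n .
\end{equation}
This condition on $S$ is open in the uniform topology. Choose $\tau_{n+1}$ so that it holds whenever $d_0(S,T_{n+1})\leq\tau_{n+1}$. By Proposition \ref{conv} it then holds for $S=T$ and every $n$.

Let $\nu$ be a $T$-invariant probability measure. Integrating \eqref{birkhoff} gives $|\int\f_j\,d\nu-\int\f_j\,d\mu|\leq\e_n$ for all $n\geq j$. Hence $\nu=\mu$. Finally, every nonempty closed invariant set supports an invariant measure, and $\mu$ has full support. So $T$ is minimal.
\end{proof}

Together with Propositions \ref{conv} and \ref{semiconj}, this proves Theorems \ref{main} and \ref{continuous}.


\section{The smooth construction on manifolds with a torus action}\label{manifolds}

We now prove Theorem \ref{smooth}. Let $\nu$ be the given measure, write $R_v$ for the action, and put $p:=\dim M-d$. If $p=0$, then $M$ is a single free orbit and Theorem \ref{main} applies. So let $p\geq1$ and $I:=(0,1)$. We use four standard facts.
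\begin{enumerate}
\item[(F1)] For an effective smooth torus action on a connected manifold, the interior points with trivial stabilizer form an open set of full measure. This set is a principal bundle over a connected manifold \cite[chapter IV]{Br}.
\item[(F2)] A connected $p$-manifold without boundary has an open subset of full measure diffeomorphic to $\R^p$, namely the complement of the cut locus of a point for a complete metric.
\item[(F3)] Any two smooth positive probability densities on $\R^p$ are related by a diffeomorphism \cite{GS}.
\item[(F4)] Divide an open cube of dimension at least two into equal subcubes. Any map permuting the subcubes by translations is a limit in measure of compactly supported, volume preserving $C^\infty$ diffeomorphisms of the cube (\cite{BG}; see also \cite{AK}).
\end{enumerate}

Principal bundles over $\R^p$ are trivial. So by (F1)--(F3), an invariant open subset of $M$ of full measure can be identified with
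\[
X:=\T^d\times I^p,
\]
in such a way that $\nu$ is the Lebesgue measure and $R_v(z,b)=(z+v,b)$. Let $\HH_X$ be the group of compactly supported, $\nu$-preserving $C^\infty$ diffeomorphisms of $X$. They extend by the identity to $M$. We regard $\kappa$ and $\Theta$ as functions on $X$ which do not depend on $b$.

\begin{proposition}\label{keysmooth}
Let $K$ be as in section \ref{hn}, $\xi:X\to K$ a $K$-equivariant Borel map, $\Phi\subset C(M)$ a finite set, and $\e>0$. There are $h\in\HH_X$, commuting with $R_k$ for $k\in K$, and trigonometric polynomials $u_\f$ such that (a) and (b) of Proposition \ref{key} hold on $(X,\nu)$.
\end{proposition}

\begin{proof}
We first remove the dependence on $b$. Consider the cube $I^{p+1}$ with coordinates $(y_1,b)$. Cut it into $N^{p+1}$ equal slabs according to the value of $y_1$, and also into $N^{p+1}$ cubes of side $1/N$. Some permutation of the subcubes of side $N^{-p-1}$ maps each slab onto one of these cubes, up to null sets. Let $W$ be the map of $X$ which acts by this permutation on $(y_1,b)$ and fixes the other coordinates. It preserves $\nu$ and commutes with the translations by $K$.

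For almost every $(z,b,b')$, the points $W(z,b)$ and $W(z,b')$ are $1/N$-close, and each of them has distribution $\nu$. Apply Lemma \ref{lusin}, on $\T^d\times[0,1]^p$, to the map whose components are $\xi$ and the bounded functions $\f\in\Phi$. For large $N$, Fubini's theorem gives $b'$ such that $\xi_0(z):=\xi(W(z,b'))$ and $\f_0(z):=\f(W(z,b'))$ satisfy
\[
\int|\xi\circ W-\xi_0|\,d\nu<\e/2,\qquad\|\f\circ W-\f_0\|_2<\e/2 .
\]
The map $\xi_0:\T^d\to K$ is $K$-equivariant. After a small change in $L^2$ we may assume that each $\f_0$ is continuous. Apply Proposition \ref{key} to $\xi_0$, the functions $\f_0$ and $\e/2$, and call the conjugacy $h_0$. Then $W\circ(h_0\times\mathrm{id})$ satisfies (a) and (b).

By the remarks after Lemma \ref{lusin}, it remains to approximate each factor of this map in measure by elements of $\HH_X$ commuting with the translations by $K$. For $W$ this is (F4). The map $h_0$ is composed of at most three maps, with displacements $(a(y),0)$, $\psi(qt)\ee_{m+1}$ and $-Ny_1\ee_m$, where $N$ now denotes the integer of Lemma \ref{disc}. In the last one, replace $-Ny_1$ by a real trigonometric polynomial in $y_1$ which is close to it in measure modulo $1$. All the displacements are now smooth and $\R^d$-valued. Multiply them by a smooth compactly supported function of $b\in I^p$ which equals $1$ outside a set of small measure. The resulting maps are shears on each torus $\T^d\times\{b\}$. They belong to $\HH_X$, commute with the translations by $K$, and give the required approximations.
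\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Define stages as before, now with $H\in\HH_X$ and $\xi:X\to K_v$. The matrix $A$ of Lemma \ref{normal} is no longer absorbed into $H$. We use it instead to reparametrize the acting torus and the coordinate $z$ on $X$, which changes neither $\HH_X$, nor $T$, nor the functions $f_\g$.

For fixed $H$, the diffeomorphism $H\circ R_v\circ H^{-1}$ of $M$ and its inverse depend continuously on $v$ in the $C^\infty$ topology. The proof of (1)--(3) in Proposition \ref{step} used only such continuity, the commutation of $h$ with $R_v$, properties (a) and (b), the equivariance of $\Theta$, and Lemmas \ref{retract} and \ref{beta}. With Proposition \ref{keysmooth} in place of Proposition \ref{key}, it therefore gives (1)--(3) on $M$, where $d_\rho$ is replaced by a complete metric on $\Diff^\infty(M)$.

Run the induction of section \ref{limit} with all $\tau_n=1$, with $\xi_1$ independent of $b$, and with a dense sequence in $C(M)$. The maps $T_n$ converge to a $\nu$-preserving $C^\infty$ diffeomorphism, and Lemma \ref{criterion} shows that it has the stated properties. For the last assertion, let $\T^2$ act on the unit sphere of $\C^2\times\R^{i}$, $i\geq0$, by rotating the two complex coordinates.
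\end{proof}


\end{document}
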